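\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Constant-Factor Approximations for Learning Line Metrics\\ and for Unit Interval Editing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study supervised metric learning under adversarial label noise. Each pair from a set of $n$ objects is labeled \emph{similar} or \emph{dissimilar}. The task is to place the objects on the real line, with similar pairs within distance $u$ and dissimilar pairs at least $\ell$ apart, while violating as few labels as possible.
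For every fixed rational ratio $\ell/u>1$ we give a randomized polynomial-time algorithm that violates $O(\OPT)$ labels. The constant is absolute and the thresholds are not relaxed. The previous algorithm, due to Ihara Centurion, Mohammadi and Sidiropoulos, violates $\widetilde{O}(n\sqrt{\OPT})+\eps n^2$ labels, relaxes the thresholds, and takes quasi-polynomial time.
Our method also gives the first constant-factor approximation for Unit Interval Editing, the problem of turning a graph into a unit interval graph with the fewest edge insertions and deletions.
The condition $\ell>u$ cannot be dropped: under the Unique Games Conjecture, no constant factor is achievable for any $\ell\leq u$.
The main tool is a random partition, obtained by iterating MinHash, that respects the hidden order of the objects and on which each wrong label has a constant expected effect.
\end{abstract}

\section{Introduction}

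Many methods of data analysis assume that the data comes with a meaningful distance function. \emph{Metric learning} aims to produce such a function from supervision \cite{Kul13}. In the contrastive form of the problem, the supervision is a set of pairs marked ``similar'' or ``dissimilar'', and one looks for an embedding into a simple host space that keeps the former near and the latter far. Labels contain mistakes, so the natural objective is the number of labels that the embedding contradicts.

\textbf{Additive vs.~multiplicative guarantees.}
Ihara Centurion, Mohammadi and Sidiropoulos \cite{IMS19} studied approximation algorithms for this objective when all pairs are labeled. They pointed out that it generalizes Correlation Clustering \cite{BBC04}, where the host is the uniform metric. The basic positive result about Correlation Clustering is that the number of disagreements can be approximated within a constant factor \cite{BBC04,CGW05,ACN08}. The guarantees of \cite{IMS19} for geometric hosts are of a weaker kind, since they lose an additive term $\eps n^2$. This term exceeds the number of similar pairs as soon as a typical object is similar to only $o(n)$ others. In that regime, even the embedding that sends all objects far from each other meets the guarantee.

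Is there a geometric host for which the error of an efficient algorithm is proportional to the number of wrong labels? In the plane it is NP-hard to decide whether all labels can be satisfied \cite{IMS19}, which excludes every multiplicative guarantee for general thresholds. On the line the noiseless problem is tractable \cite{IMS19}. We show that on the line the answer is positive.

\subsection{Problem formulation}

We use the model of \cite{IMS19}. An instance $(X,\cS,\cD,u,\ell)$ consists of a set $X$ of $n$ objects, a partition of $\binom{X}{2}$ into similar pairs $\cS$ and dissimilar pairs $\cD$, and thresholds $u,\ell>0$. An embedding $f:X\to\mathbb{R}$ \emph{violates} $\{v,w\}\in\cS$ if $|f(v)-f(w)|>u$, and it violates $\{v,w\}\in\cD$ if $|f(v)-f(w)|<\ell$. We write $\cost(f)$ for the number of violated pairs, and $\OPT$ for the minimum cost of an embedding.

We also consider the case of a \emph{sharp threshold}, in which there is no $\ell$, and a dissimilar pair is violated if $|f(v)-f(w)|\leq u$. The graphs whose edges are the pairs at distance at most $u$ under some $f$ are the \emph{unit interval graphs}, also known as proper interval graphs \cite{Rob69}. The sharp case is therefore \emph{Unit Interval Editing}: change the fewest pairs of the graph $(X,\cS)$ so that it becomes a unit interval graph. This problem is NP-hard \cite{BBD06}.

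\subsection{Our contribution}

\textbf{Constant-factor approximations.}
Our two main results hold for arbitrary inputs. There is no assumption on the degrees of $(X,\cS)$, or on the number or location of the wrong labels.

\begin{theorem}[Learning the line with a sharp threshold]\label{thm:sharp}
There is a randomized polynomial-time algorithm which, given a graph $G$, computes a unit interval graph on the same vertex set that differs from $G$ in $O(\OPT)$ pairs, with high probability.
\end{theorem}

\begin{theorem}[Learning the line with a margin]\label{thm:margin}
Let $\ell/u=p/q$ for integers $p>q\geq 1$. There is a randomized algorithm which, given $(X,\cS,\cD,u,\ell)$, runs in time $n^{O(p)}$ and computes $\widehat f:X\to\mathbb{R}$ with $\cost(\widehat f)=O(\OPT)$, with high probability. The constant in the approximation ratio does not depend on $p$ or $q$.
\end{theorem}

To our knowledge, no constant-factor approximation was known for either problem. In the terminology of \cite{IMS19}, suppose that the best embedding has accuracy $1-\zeta$, that is, it satisfies this fraction of the pairs. Their algorithm attains accuracy $1-O(\zeta^{1/2}\log^{3/4}n\,(\log\log n)^{1/2})-\eps$ in quasi-polynomial time, after relaxing the thresholds by a factor $1+\eps'$. Theorem~\ref{thm:margin} attains accuracy $1-O(\zeta)$ in polynomial time, with the original thresholds and for every $\zeta\geq0$. Our proofs give a ratio of $12000$ and a polynomial of large degree. We have optimized neither.

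If the thresholds are part of the input, the same guarantee holds with an arbitrarily small relaxation.

\begin{corollary}[Arbitrary margins]\label{cor:general}
Given an instance with $\ell>u$ and $\eps\in(0,1)$, one can compute in randomized time $n^{O(1/\eps)}$ an embedding that, with high probability, violates $O(\OPT)$ pairs with respect to the thresholds $u$ and $\ell/(1+\eps)$. Here $\OPT$ refers to $u$ and $\ell$, and the constant does not depend on $\eps$.
\end{corollary}

\textbf{Hardness.}
A simple reduction shows that the condition $\ell>u$ marks the boundary of constant-factor approximability.

\begin{theorem}[Hardness of learning the line with overlapping thresholds]\label{thm:hard}
Fix rationals $0<\ell\leq u$. Assuming the Unique Games Conjecture, it is NP-hard to approximate $\OPT$ within any constant factor. If $\ell\leq u/2$ then, unconditionally, it is NP-hard to decide whether $\OPT=0$.
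\end{theorem}

The exact algorithm of \cite{IMS19} for noiseless instances is stated with no restriction on the thresholds. Its proof uses that points within distance $u$ are similar, so it should be read as a result for $\ell>u$.

\subsection{Overview of our techniques}

An optimal embedding orders the objects, and the main task is to recover enough of this order. Two things make this difficult. First, degrees can vary enormously along the line, so a single wrong label can displace an object that takes part in many similar pairs. Second, we cannot cut the line into short pieces, as is done in \cite{IMS19}, because a cut is not free even when $\OPT=0$. The algorithm has four steps.

\begin{description}
\item[Step 1: Partitioning.]
We rank the objects at random, and let each object point to the earliest member of its closed neighborhood in $(X,\cS)$. Following the pointers partitions $X$ into \emph{basins}. Without noise, the basins are intervals of the hidden order, and the similar pairs link them in a chain of edges and triangles. With noise, some objects are diverted. Our key lemma shows that the sum of the degrees of the diverted objects is $O(\OPT)$ in expectation, although the pointer paths can be long. Hence we can afford to give up on these objects, even though we cannot identify them.

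\item[Step 2: Ordering each basin.]
Up to small displacements, the order inside a basin is determined by $O(\log n)$ left-or-right decisions. We try all of them. This gives a polynomial list of candidate orders for each basin, one of which is nearly consistent with the optimum.

\item[Step 3: Arranging the basins.]
We weight each pair of basins by the number of similar pairs between them, and take a maximum spanning tree. An exchange argument shows that some near-optimal solution strings the basins together along edges of this tree.

\item[Step 4: Computing the embedding.]
A dynamic program on the tree selects the arrangement and the candidate orders. It evaluates each local choice by a linear program, which also decides which objects to give up on. This is the only step that depends on $u$ and $\ell$.
\end{description}

\subsection{Related work}

\textbf{Metric learning and metric fitting.}
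The closest work is \cite{IMS19}. It also gives additive guarantees for higher-dimensional Euclidean spaces and for trees, which we do not consider. Fan et al.~\cite{FIM+20} study learning the line from dense ordinal constraints. Constant-factor approximations are known for fitting ultrametrics to numerical distances, both in total error \cite{CDK+21} and in the number of disagreements \cite{CFLM22}.

\textbf{Graph editing and seriation.}
Cao \cite{Cao17} showed that Unit Interval Editing is fixed-parameter tractable, and gave a fast $6$-approximation for the vertex deletion variant. Natanzon, Shamir and Sharan \cite{NSS01} obtained constant factors for editing bounded-degree graphs into classes with finitely many forbidden induced subgraphs. Unit Interval Editing is also the problem of fitting a Robinsonian matrix to a binary similarity matrix in the $\ell_1$ norm, a form of seriation with errors that arises in genome assembly \cite{RSVd18}. Chepoi and Seston \cite{CS11} gave a $16$-approximation for seriation in the $\ell_\infty$ norm. Ghandehari and Janssen \cite{GJ19} study the $\ell_1$ problem for a given order, and note that it is then a linear program. Section~\ref{sec:sharp} uses this program with additional variables for outliers.

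\textbf{Random rankings.}
The earliest element of a set under a random ranking is Broder's MinHash \cite{Bro97}. Its behavior on a sliding window underlies the winnowing method \cite{SWA03}, and random rankings also drive the pivot algorithm for Correlation Clustering \cite{ACN08}. Bounding the expected number of rank-decreasing paths through an edge is an idea from the analysis of random greedy algorithms \cite{YYI12,BCMT22}. Our bound is weighted by degrees, and its proof uses the geometry of the line. The analysis of sorting by noisy scores in Lemma~\ref{lem:candidate} follows an argument of Coppersmith, Fleischer and Rudra \cite{CFR10} for tournaments.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:basins}, \ref{sec:orders} and \ref{sec:plans} carry out Steps 1, 2 and 3. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, and Theorem~\ref{thm:margin} and Corollary~\ref{cor:general} are proved in Section~\ref{sec:margin}. Section~\ref{sec:hard} contains the proof of Theorem~\ref{thm:hard}.

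\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:hard}, either $\ell>u$ or the threshold is sharp. Two real numbers are \emph{close} if their distance is less than $\ell$ (at most $u$, in the sharp case). They are \emph{ambiguous} if their distance lies in $(u,\ell)$; in the sharp case no pair is ambiguous. An embedding violates a pair exactly when the pair is ambiguous, or similar and not close, or dissimilar and close.

Let $G=(X,\cS)$, and let $N[v]$ be the closed neighborhood of $v$ in $G$. We write $\deg(v)=|N[v]|$ and $\vol(Z)=\sum_{v\in Z}\deg(v)$. For $g:X\to\mathbb{R}$ and $Z\subseteq X$, define
\[
\cost(g,Z)=\vol(Z)+\#\{\text{violated pairs of }\cS\}+\#\{\text{violated pairs of }\cD\text{ disjoint from }Z\}.
\]
Moving each vertex of $Z$ far from all other vertices gives an embedding of cost at most $\cost(g,Z)$. It therefore suffices to find a pair $(g,Z)$ of small cost.

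\textbf{The optimal solution.}
Fix an optimal embedding $f^*$. For the analysis only, identify $X$ with $\{1,\ldots,n\}$ so that $f^*$ is nondecreasing. Let $H$ be the graph of pairs whose images under $f^*$ are close. If $v<w$ are adjacent in $H$, then the interval $[v,w]$ is a clique of $H$. The closed neighborhood of $v$ in $H$ is an interval $N^*[v]=[a(v),b(v)]$, where $a$ and $b$ are nondecreasing. With $t(v)=a(v)+b(v)$, it follows that
\begin{equation}\label{eq:t}
|N^*[v]\sd N^*[w]|\leq |t(v)-t(w)|,\quad\text{with equality if } N^*[v]\cap N^*[w]\neq\emptyset .
\end{equation}
Let $\cE=\cS\sd E(H)$ and $e(v)=|N[v]\sd N^*[v]|$. Since $f^*$ violates every pair in $\cE$, we have $|\cE|\leq\OPT$ and $\sum_v e(v)\leq 2\,\OPT$.

\textbf{Random rankings.}
A \emph{ranking} is a bijection $\rk:X\to\{1,\ldots,n\}$, and $v$ is \emph{earlier} than $w$ if $\rk(v)<\rk(w)$. We use two standard facts about a uniformly random ranking. First, let $U_0\subset U_1\subset\cdots\subset U_k$, let $x_0\in U_0$, and let $x_i\in U_i\setminus U_{i-1}$ for $i\geq1$. Then
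\begin{equation}\label{eq:nested}
\Pr[x_i\text{ is the earliest vertex of }U_i\text{ for all }i]=\prod_{i=0}^k\frac1{|U_i|},
\end{equation}
because conditioning on the last event leaves the relative ranks in $U_{k-1}$ uniform. Second, call an entry of a fixed sequence of $m\leq n$ distinct vertices a \emph{record} if it is earlier than all preceding entries. The $i$-th entry is a record with probability $1/i$, and these events are independent. So the number $R$ of records satisfies $\Ex[2^R]=m+1$, and
\begin{equation}\label{eq:records}
\Pr[R>L]\leq (n+1)2^{-L}.
\end{equation}

\section{Partitioning into basins}\label{sec:basins}

This section defines the random partition. We first describe the partition that the hidden graph $H$ would produce. We then show that the input $G$ produces almost the same one.

Choose a uniformly random ranking $\rk$, and let $c(v)$ be the earliest vertex of $N[v]$. Ranks decrease along the \emph{trajectory} $v,c(v),c(c(v)),\ldots$ until it reaches a fixed point of $c$, which we call a \emph{root}. The \emph{basin} of a root is the set of vertices whose trajectories end there. Let $c^*(v)$ be the earliest vertex of $N^*[v]$. \emph{True} trajectories, roots and basins are defined in the same way from $c^*$.

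\subsection{The structure of true basins}

An interval $B$ is \emph{spanned} if some edge of $H$ has one endpoint strictly to the left of $B$ and the other strictly to the right of $B$.

\begin{lemma}[True basins]\label{lem:true}
The following hold for every ranking.
\begin{description}
\item{(1)} Every true basin is an interval, and every true trajectory is monotone.
\item{(2)} Let $[v_0,v_1]$ be a true basin with root $r$. If $v_0\leq v<w\leq r$, then $\rk(c^*(w))\leq\rk(c^*(v))$. Moreover, for every $v\in[v_0,r]$, the vertex $c^*(v)$ is a record of the sequence $v_0,v_0+1,\ldots,n$. The mirror images of these statements hold on $[r,v_1]$.
\item{(3)} No two consecutive true basins are both spanned.
\end{description}
\end{lemma}

\begin{proof}
(1) The map $c^*$ is nondecreasing. Indeed, if $v<w$ and $c^*(w)<c^*(v)$, then
\[
a(v)\leq a(w)\leq c^*(w)<c^*(v)\leq b(v)\leq b(w).
\]
Both $c^*(v)$ and $c^*(w)$ would lie in $N^*[v]\cap N^*[w]$, and each would be earlier than the other. The orbits of a nondecreasing map are monotone, and the level sets of its $n$-th iterate are intervals.

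(2) The true trajectory of $v$ increases to $r$. If it visits $w$, the inequality holds because ranks decrease along it. Otherwise it has a vertex $x$ with $x<w<c^*(x)$. Then $c^*(x)\in N^*[w]$, and so $\rk(c^*(w))\leq \rk(c^*(x))\leq\rk(c^*(v))$.

For the second claim, let $v_0\leq x<c^*(v)$. If $x<v$, then $\rk(x)\geq\rk(c^*(x))\geq\rk(c^*(v))$ by the first claim. If $x\geq v$, then $x\in N^*[v]$. In both cases $c^*(v)$ is earlier than $x$.

(3) A true root is the earliest vertex of its own neighborhood, so distinct true roots are not adjacent in $H$. Suppose that an edge $\{x,y\}$ with $x<y$ spans a true basin $B$ with root $r$. The clique $[x,y]$ contains $r$, and hence no other true root. Thus $x$ and $y$ lie in the two true basins next to $B$. Since $r\in N^*[x]\cap N^*[y]$, the roots of both of these basins are earlier than $r$. Two consecutive spanned basins would therefore each have an earlier root than the other.
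\end{proof}

\subsection{Stability under noise}

A vertex is \emph{clean} if $c(x)=c^*(x)$ for every $x$ on its true trajectory, and \emph{dirty} otherwise. The two trajectories of a clean vertex coincide and consist of clean vertices. Consequently, if a basin contains a clean vertex, then its root $r$ is a clean true root, and all its clean vertices lie in the true basin of $r$. Let $\delta$ be the volume of the set of dirty vertices.

\begin{lemma}[Stability of the partition]\label{lem:stable}
$\Ex[\delta]\leq 10\,\OPT$.
\end{lemma}

\begin{proof}
Write $N^+[v]=N[v]\cup N^*[v]$. Let $v_0$ be dirty, and let $v_0,v_1,\ldots,v_k=x$ be its true trajectory up to the first vertex $x$ with $c(x)\neq c^*(x)$. Let $v_{k+1}=z$ be the earliest vertex of $N^+[x]$. Then $\{x,z\}\in\cE$, since otherwise $c(x)=z=c^*(x)$. We charge $\deg(v_0)$ to the ordered pair $(x,z)$. There are at most $2\,\OPT$ such pairs, so it suffices to show that each receives an expected charge of at most $5$.

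Fix $(x,z)$, and consider a sequence $v_0,\ldots,v_k=x$ that arises in this way for some ranking. Put $U_i=N^+[v_0]\cup\cdots\cup N^+[v_i]$. Whenever the sequence arises, $v_{i+1}$ is the earliest vertex of $N^+[v_i]$ for each $i\leq k$, and ranks strictly decrease along $v_0,\ldots,v_{k+1}$. Hence $v_{i+1}$ is the earliest vertex of $U_i$, and $v_{i+1}\notin U_{i-1}$ for $i\geq1$. By \eqref{eq:nested} and $\deg(v_0)\leq|U_0|$, the expected charge due to this sequence is at most
\begin{equation}\label{eq:charge}
\prod_{i=1}^k\frac{1}{|U_i|}.
\end{equation}
The sequence with $k=0$ contributes at most $1$. All other sequences are monotone by Lemma~\ref{lem:true}(1). By symmetry, it remains to show that the increasing sequences with $k\geq1$ contribute at most $2$ in total.

In such a sequence, $v_i$ is adjacent in $H$ to $v_{i+1}$ for $i\leq k-1$, and it is not adjacent to $v_{i+2}$ for $i\leq k-2$. Define the disjoint intervals
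\[
Q_{k-1}=[a(v_k),v_k),\qquad Q_i=[a(v_{i+1}),a(v_{i+2}))\quad (0\leq i\leq k-2).
\]
Then $v_i\in Q_i$. Also, $Q_i$ is contained in the clique $[a(v_{i+1}),v_{i+1}]$, so $Q_i\subseteq N^*[v_i]$. It follows that $U_i\supseteq Q_1\cup\cdots\cup Q_i$ for $1\leq i\leq k-1$, and that $U_k\supseteq Q_0\cup\cdots\cup Q_{k-1}$. Applying \eqref{eq:nested} again, we see that \eqref{eq:charge} is at most the probability of the following auxiliary event:
\begin{quote}
$v_i$ is the earliest vertex of $Q_1\cup\cdots\cup Q_i$ for all $1\leq i\leq k-1$, and $v_0$ is the earliest vertex of $Q_0\cup\cdots\cup Q_{k-1}$.
\end{quote}

We claim that any one ranking satisfies the auxiliary events of at most two sequences. Under the auxiliary event, each $v_i$ with $i<k$ is the earliest vertex of $Q_i$. Thus $v_{k-j}=w_j$ for all $j\leq k$, where $w_0=x$, $w_1$ is the earliest vertex of $[a(x),x)$, and $w_{j+1}$ is the earliest vertex of $[a(w_j),a(w_{j-1}))$. The vertices $w_j$ depend only on $x$ and on the ranking, so the sequence is determined by $k$. If $k\geq2$, the event also implies
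\[
\rk(w_k)<\rk(w_1)<\rk(w_2)<\cdots<\rk(w_{k-1}),
\]
so $k$ is the least index $j\geq 2$ for which $w_j$ is earlier than $w_1$. This leaves $k=1$ and at most one other value, which proves the claim. The probabilities of the auxiliary events therefore sum to at most $2$.
\end{proof}

\section{Candidate orders for a basin}\label{sec:orders}

Here we compute a list of polynomially many linear orders for each basin. We then show that one order from each list can be made consistent with $f^*$ at a total cost of $O(\OPT)$.

\subsection{Constructing the lists}

A \emph{cell} is a nonempty set of the form $c^{-1}(x)$, and $x$ is its \emph{center}. Each basin $B$ is a union of cells. The cell centered at the root of $B$ is \emph{central}, and the other cells are \emph{outer}. For every vertex $v$, let
\[
F(v)=N[v]\sd N[c(v)],\qquad \kappa(v)=|F(v)|,\qquad F^*(v)=N^*[v]\sd N^*[c(v)].
\]
The last set is used only in the analysis. Note that $|F(v)\sd F^*(v)|\leq e(v)+e(c(v))$.

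Choose a second uniformly random ranking, independent of $\rk$. The \emph{tag} of a nonempty set is its earliest element in the second ranking. Elsewhere, ``earliest'' and ``latest'' continue to refer to $\rk$. The \emph{classes} of $B$ are its outer cells, together with the sets obtained by grouping the vertices $v$ of the central cell with $F(v)\neq\emptyset$ according to the tag of $F(v)$. The \emph{weight} of $v$ is $\deg(v)$ if its cell is outer, and $\kappa(v)$ if its cell is central. The weight of a class is the sum of the weights of its vertices.

Let $L=\lceil\log_2(16n(n+1))\rceil$. We \emph{retain} the $8L$ heaviest classes of $B$, or all of them if there are fewer. Each assignment of signs $\pm1$ to the retained classes gives one \emph{candidate order} of $B$, as follows. Let $s(v)$ be the sign of the retained class containing $v$, and let $s(v)=+1$ if there is none. We list
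\begin{itemize}
\item the outer cells of sign $-1$, from the latest center to the earliest, then
\item the central cell, then
\item the outer cells of sign $+1$, from the earliest center to the latest.
\end{itemize}
Inside each cell we sort by nondecreasing $s(v)\kappa(v)$. Each basin has at most $2^{8L}=n^{O(1)}$ candidate orders.

\subsection{Existence of a good candidate}

The \emph{side} of a vertex $v$ in a basin with root $r$ is $-1$ if $v<r$, and $+1$ otherwise. A vertex of an outer cell is \emph{good} if it is clean. A vertex $v$ of the central cell is \emph{good} if $v\in N^*[r]$ and the sets $F(v)$ and $F^*(v)$ are nonempty and have the same tag. All other vertices are \emph{bad}. Let $\beta$ be the total weight of the bad vertices, and let
\[
\eta=\sum_{v\text{ clean}}\bigl(e(v)+e(c(v))\bigr).
\]

\begin{lemma}\label{lem:expect}
$\Ex[\beta]\leq16\,\OPT$ and $\Ex[\eta]\leq6\,\OPT$.
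\end{lemma}

\begin{proof}
The bad vertices in outer cells have total weight at most $\delta$, which contributes at most $10\,\OPT$ to $\Ex[\beta]$. Roots have weight zero. Consider an ordered pair $(v,r)$ with $\{v,r\}\in\cS$. The probability that $r$ is a root and $c(v)=r$ equals $1/|N[v]\cup N[r]|$.

If $v\notin N^*[r]$, then $\{v,r\}\in\cE$. Since $\kappa(v)\leq|N[v]\cup N[r]|$, such pairs contribute at most $2\,\OPT$ in total.

If $v\in N^*[r]$ and $F(v)\neq\emptyset$, then $v$ is bad only if the tag of $F(v)\cup F^*(v)$ lies in $F(v)\sd F^*(v)$. Averaged over the second ranking, the contribution of $v$ is at most
\[
|F(v)|\cdot\frac{|F(v)\sd F^*(v)|}{|F(v)\cup F^*(v)|}\leq e(v)+e(r).
\]
Such pairs therefore contribute at most $\sum_{(v,r)}\bigl(e(v)/\deg(v)+e(r)/\deg(r)\bigr)\leq4\,\OPT$. This proves the first bound.

For the second bound, a clean vertex $v$ has $c(v)=c^*(v)$, and
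\[
\Ex\Bigl[\sum_v e(c^*(v))\Bigr]=\sum_x e(x)\sum_{v\in N^*[x]}\frac1{|N^*[v]|}.
\]
The set $N^*[x]$ is the union of the cliques $[a(x),x]$ and $[x,b(x)]$, and each clique contributes at most $1$ to the inner sum. Hence $\Ex[\eta]\leq 2\,\OPT+4\,\OPT$.
\end{proof}

We call the pair of rankings \emph{typical} if, in every basin, at most $4L$ classes contain a good vertex.

\begin{lemma}\label{lem:classes}
Good vertices in the same class have the same side. The rankings are typical with probability at least $3/4$.
\end{lemma}

\begin{proof}
Consider a basin with root $r$. By Lemma~\ref{lem:true}(1), a good vertex of an outer cell has the same side as the center of that cell. By Lemma~\ref{lem:true}(2), the centers of such cells on one side of $r$ are records, for $\rk$, of a single sequence of the form $i,i+1,\ldots,n$ or $i,i-1,\ldots,1$. There are $2n$ such sequences.

For the central cell, note that every $v\in N^*[r]$ satisfies $a(v)\leq r\leq b(v)$, and so
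\[
N^*[v]\sd N^*[r]=
\begin{cases}
[a(r),a(v))\cup(b(r),b(v)]\ \subseteq\ [a(r),r)\cup(b(r),n] & \text{if } v\geq r,\\
[a(v),a(r))\cup(b(v),b(r)]\ \subseteq\ [1,a(r))\cup(r,b(r)] & \text{if } v<r.
\end{cases}
\]
Sets from different sides are disjoint, so the tag of $F^*(v)$ determines the side of a good vertex $v$. The sets from one side are nested. They are therefore prefixes of a sequence that depends only on $H$, $r$ and the side, and their tags are records of this sequence for the second ranking. This gives $2n$ further sequences.

By \eqref{eq:records} and the union bound, with probability at least $3/4$ none of these $4n$ sequences has more than $L$ records. The rankings are then typical.
\end{proof}

\begin{lemma}[Good candidate orders]\label{lem:candidate}
Suppose that the rankings are typical. Then there exist a set $Y$ of clean vertices containing every clean root, a candidate order $\sigma_B$ for each basin $B$, and a permutation $\pi$ of $Y$, such that:
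\begin{description}
\item{(1)} For every basin $B$, the map $\pi$ sends $Y\cap B$ to itself and is increasing along $\sigma_B$.
\item{(2)} $\vol(X\setminus Y)\leq\delta+\beta$.
\item{(3)} The embedding $f^*\circ\pi$ of $Y$ violates at most $2\,\OPT+2\eta+8\beta$ pairs.
\end{description}
\end{lemma}

\begin{proof}
Call a good vertex \emph{lost} if its class is not retained. If a basin has a lost vertex, then at least $4L$ of its retained classes consist entirely of bad vertices. Each of them is at least as heavy as each of the at most $4L$ classes that contain lost vertices. So the total weight of the lost vertices is at most $\beta$.

Let $Y$ consist of the clean vertices, except for the lost vertices of outer cells. Then (2) holds. Give each retained class that has good vertices their common side as its sign, and give the other retained classes the sign $+1$. Let $\sigma_B$ be the resulting candidate order of $B$.

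For every vertex of $Y$ in an outer cell, $s(v)$ is its side. Thus, by Lemma~\ref{lem:true}(2), vertices of $Y\cap B$ from different cells appear in $\sigma_B$ in increasing order. For each cell $C$, let $\pi$ send the $i$-th vertex of $Y\cap C$ in $\sigma_B$ to the $i$-th smallest vertex of $Y\cap C$. Then (1) holds.

Let $v\in Y$. By \eqref{eq:t} and Lemma~\ref{lem:true}(1), the difference $t(v)-t(c(v))$ equals $|F^*(v)|$ times the side of $v$. Define $\widehat t(v)=t(c(v))+s(v)\kappa(v)$. If $s(v)$ is the side of $v$, then $|\widehat t(v)-t(v)|\leq e(v)+e(c(v))$. Otherwise the bound increases by $2\kappa(v)$, and $v$ is a bad or lost vertex of a central cell. Therefore
\[
\sum_{v\in Y}|\widehat t(v)-t(v)|\leq\eta+4\beta .
\]
Inside each cell, both $\widehat t$ and $t\circ\pi$ are nondecreasing along $\sigma_B$. The monotone matching between two lists of reals minimizes the sum of absolute differences, so $\sum_{v\in Y}|\widehat t(v)-t(\pi(v))|\leq\sum_{v\in Y}|\widehat t(v)-t(v)|$. By \eqref{eq:t} and the triangle inequality,
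\begin{equation}\label{eq:moved}
\sum_{v\in Y}|N^*[v]\sd N^*[\pi(v)]|\leq\sum_{v\in Y}|t(v)-t(\pi(v))|\leq2\eta+8\beta .
\end{equation}

Take the adjacency matrix of $H[Y]$, with ones on the diagonal. Apply $\pi$ first to its rows and then to its columns. By \eqref{eq:moved}, each of the two operations changes at most $2\eta+8\beta$ entries. So there are at most $2\eta+8\beta$ unordered pairs $\{v,w\}\subseteq Y$ for which exactly one of $\{v,w\}$ and $\{\pi(v),\pi(w)\}$ is an edge of $H$. Any other pair violated by $f^*\circ\pi$ lies in $\cE$, or is mapped by $\pi$ to a pair that is ambiguous under $f^*$. There are at most $\OPT$ pairs of each kind, which gives (3).
\end{proof}

\section{Arranging the basins along a tree}\label{sec:plans}

We next restrict the ways in which the basins may be put together. The restricted family contains a near-optimal solution, and it can be searched by dynamic programming.

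For distinct basins $B$ and $B'$, let $W(B,B')$ be the number of similar pairs between them. Let $T$ be a maximum-weight spanning tree of the complete graph on the basins, with weights $W$.

A \emph{group} is a set of at most three basins that is connected in $T$, together with a linear order of their vertices. This order must be a concatenation of one candidate order from each of the basins, taken in any sequence. There are $n^{O(1)}$ groups. A \emph{chain} is a sequence of disjoint groups in which consecutive groups are joined by an edge of $T$. Its vertices are ordered by concatenation. A \emph{plan} is a collection of chains in which every basin occurs exactly once.

An embedding $g$ \emph{follows} a plan if it is nondecreasing along each chain, and any two vertices with close images lie in the same group or in consecutive groups of a chain.

\subsection{Existence of a cheap plan}

\begin{lemma}[Existence of a cheap plan]\label{lem:plan}
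With probability at least $1/2$, there exist a plan, an embedding $g$ that follows it, and a set $Z\subseteq X$, such that $\cost(g,Z)\leq1000\,\OPT$.
\end{lemma}

\begin{proof}
Suppose that the rankings are typical, and take $Y$, $\sigma_B$ and $\pi$ from Lemma~\ref{lem:candidate}. Each basin with a clean root corresponds to the true basin with the same root. Through this correspondence we order these basins from left to right, and call them spanned or unspanned.

Let $R$ be the graph on the basins in which $B$ and $B'$ are adjacent if some edge of $H$ joins a clean vertex of $B$ to a clean vertex of $B'$. No edge of $R$ passes over an unspanned true basin. By Lemma~\ref{lem:true}(3), at most one true basin lies between two successive unspanned ones. Hence every block of $R$ that has an edge is a single edge or a triangle. Moreover, a spanned basin can be adjacent in $R$ only to the two basins whose true basins are next to its own, and these are unspanned.

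Call the connected components of $T\cap R$ \emph{pieces}. We first bound the number of similar pairs between different pieces. Let $M$ be the total weight of the pairs of basins that are not edges of $R$. A similar pair counted in $M$ has a dirty endpoint or lies in $\cE$, so $M\leq\delta+\OPT$. Let $J$ be the set of edges of $R$ that join different pieces. From each block of $R$ that has an edge in $J$, select a heaviest such edge, and let $J'$ be the selected set. Then $W(J)\leq3W(J')$.

The graph $(T\cap R)\cup J'$ is a forest. Indeed, a cycle in it would be a triangle with one edge in $J'$ and two edges in $T\cap R$, and then the edge in $J'$ would not join different pieces. This forest extends to a spanning tree, whose weight is at most $W(T)$. Therefore $W(J')\leq W(T\setminus R)\leq M$, and the number of similar pairs between different pieces is at most
\begin{equation}\label{eq:cut}
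M+W(J)\leq4(\delta+\OPT).
\end{equation}

We now turn each piece into a chain, using the order $\sigma_B$ in each basin $B$. A piece with one basin becomes a single group. In a larger piece all roots are clean. There we attach each spanned basin to one of its neighbors in $T\cap R$. Each unspanned basin then forms a group with the at most two basins attached to it, listed from left to right. These groups correspond to disjoint intervals of true basins, and we list the groups from left to right as well. Since every group contains an unspanned basin, edges of $R$ inside the piece join only equal or consecutive groups. Since the piece is connected in $T\cap R$, consecutive groups are joined by an edge of $T$. We have thus obtained a plan.

Set $g(v)=f^*(\pi(v))$ for $v\in Y$, and let $Z=X\setminus Y$. In a basin $B$ with a clean root, the set $Y\cap B$ is nonempty. Give each vertex of $Z\cap B$ the value of the last vertex of $Y$ that precedes it in $\sigma_B$, or of the first vertex of $Y$ in $\sigma_B$ if none precedes it. On any other basin, let $g$ be constant. Finally, translate the images of the pieces far apart.

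By Lemma~\ref{lem:candidate}(1), $g$ is nondecreasing along each chain. Up to the translation, every value of $g$ on a basin with a clean root is the $f^*$-image of a clean vertex of that basin. So two vertices of different basins have close images only if these basins lie in one piece and are adjacent in $R$. Hence $g$ follows the plan.

At most $\vol(Z)$ similar pairs meet $Z$. By Lemma~\ref{lem:candidate} and \eqref{eq:cut},
\[
\cost(g,Z)\leq2(\delta+\beta)+4(\delta+\OPT)+(2\,\OPT+2\eta+8\beta)=6\,\OPT+6\delta+10\beta+2\eta .
\]
The right-hand side is defined for all pairs of rankings. By Lemmas~\ref{lem:stable} and \ref{lem:expect}, its expectation is at most $238\,\OPT$. By Markov's inequality it is at most $1000\,\OPT$ with probability at least $3/4$. Together with Lemma~\ref{lem:classes}, this proves the lemma.
\end{proof}

\subsection{Optimizing over plans}

We allow each group to carry a \emph{label} from a given finite set. Suppose that we are given numbers $\phi(\Gamma)$ and $\psi(\Gamma,\Gamma')$ in $\mathbb{Q}\cup\{+\infty\}$, for labeled groups $\Gamma$ and $\Gamma'$. The \emph{value} of a plan with labeled groups is the sum of $\phi(\Gamma)$ over its groups, plus the sum of $\psi(\Gamma,\Gamma')$ over all pairs in which $\Gamma'$ immediately follows $\Gamma$ in a chain.

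\begin{lemma}[Computing an optimal plan]\label{lem:dp}
A labeled plan of minimum value can be computed in time polynomial in the size of the tables $\phi$ and $\psi$.
\end{lemma}

\begin{proof}
Root $T$ arbitrarily, and let $T_B$ be the subtree rooted at $B$. Let $\Gamma$ be a labeled group with topmost basin $B$, and let $I\subseteq\{\text{predecessor},\text{successor}\}$. Let $V(\Gamma,I)$ be the minimum value of a labeled plan for $T_B$ that contains $\Gamma$, and in which $\Gamma$ has exactly the chain neighbors named in $I$.

Deleting the basins of $\Gamma$ from $T_B$ leaves subtrees $T_{B_1},\ldots,T_{B_j}$. Every other group lies inside one of them, and the only edge of $T$ leaving $T_{B_i}$ joins $B_i$ to $\Gamma$. The plans counted in $V(\Gamma,I)$ are therefore exactly those obtained as follows. Take a labeled plan for each $T_{B_i}$. If $I$ asks for a predecessor, choose an index $i$ such that the group containing $B_i$ has no successor, and make $\Gamma$ its successor. If $I$ asks for a successor, proceed symmetrically with a different index.

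We enumerate the at most two chosen indices and the table entries used for them. For every other index $i$ we take the smallest entry whose group has topmost basin $B_i$. This fills in $V$ from the leaves up, and the answer is the smallest entry at the root of $T$.
\end{proof}

\section{Learning the line with a sharp threshold}\label{sec:sharp}

To apply Lemma~\ref{lem:dp}, we need local costs whose sum approximates $\cost(g,Z)$. For a sharp threshold we obtain them from the following characterization. Say that a graph on a linearly ordered set has the \emph{umbrella property} if the interval between the endpoints of any edge, endpoints included, is a clique. Every such graph is a unit interval graph \cite{Rob69,LO93}, and an embedding that realizes it can be computed in polynomial time \cite{CKN+95}. For a fixed order, the umbrella property is preserved under taking unions of edge sets.

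\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Compute the basins, the candidate orders and the tree $T$. For a linearly ordered set $U\subseteq X$, let $\lambda(U)$ be the minimum of
\[
\sum_{v\in U}\deg(v)\,y_v+\sum_{\{v,w\}\in\cS\cap\binom U2}(1-x_{vw})+\sum_{\{v,w\}\in\cD\cap\binom U2}\max\{0,\,x_{vw}-y_v-y_w\}
\]
over all $x_{vw},y_v\in[0,1]$ such that $x_{vw}\geq x_{v'w'}$ whenever $v'\preceq v\prec w\preceq w'$ in $U$. This is a linear program. Let $\phi(\Gamma)$ be $\lambda(\Gamma)$ minus the number of similar pairs inside $\Gamma$. Let $\psi(\Gamma,\Gamma')$ be $\lambda(\Gamma\Gamma')$ minus the number of similar pairs between $\Gamma$ and $\Gamma'$, where $\Gamma\Gamma'$ is the concatenation. No labels are needed.

The \emph{windows} of a plan are its groups and the concatenations of two consecutive groups. The value of the plan plus $|\cS|$ equals
\[
\Phi=\sum_{\text{windows }U}\lambda(U)+\#\{\text{similar pairs contained in no window}\}.
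\]
By Lemma~\ref{lem:dp}, we can find a plan that minimizes $\Phi$ in polynomial time.

Suppose that $g$ follows some plan, and let $Z\subseteq X$. In each window of that plan, let $x_{vw}$ indicate that $g(v)$ and $g(w)$ are close, and let $y_v$ indicate that $v\in Z$. This solution is feasible because $g$ is nondecreasing along the window. Every vertex, and hence every pair, lies in at most three windows. A similar pair that lies in no window is violated by $g$. So that plan has $\Phi\leq3\,\cost(g,Z)$. By Lemma~\ref{lem:plan}, the computed plan has $\Phi\leq3000\,\OPT$ with probability at least $1/2$.

Take an optimal solution of the linear program in each window of the computed plan. Let $H'$ consist of the pairs that have $x_{vw}\geq3/4$ in some window, and let $Z'$ consist of the vertices that have $y_v\geq1/4$ in some window. Order $X$ by concatenating the chains. Each window is an interval of this order, and the pairs that it contributes to $H'$ have the umbrella property. Hence so does $H'$, and we can compute an embedding $g'$ whose close pairs are exactly the edges of $H'$.

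Each $v\in Z'$ contributes at least $\deg(v)/4$ to $\Phi$. Each similar pair outside $H'$ contributes at least $1/4$, and so does each dissimilar pair in $H'$ that is disjoint from $Z'$. Therefore $\cost(g',Z')\leq4\Phi$. Moving the vertices of $Z'$ away gives an embedding, and thus a unit interval graph, of cost at most $12000\,\OPT$ with probability at least $1/2$. The best of $O(\log n)$ independent runs meets this bound with high probability.
\end{proof}

\section{Learning the line with a margin}\label{sec:margin}

When $\ell>u$, an order with the umbrella property no longer suffices, since ambiguous distances are also penalized. We therefore compute actual coordinates inside each group, and use the labels to record how a group meets its neighbors.

\begin{proof}[Proof of Theorem \ref{thm:margin}]
By scaling, assume that $u=q$ and $\ell=p$. Compute the basins, the candidate orders and the tree $T$.

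\emph{Labels and placements.}
A label of a group $\Gamma$ consists of two \emph{gaps} $\gamma^-,\gamma^+\in\{0,\ldots,p\}$ and two \emph{profiles}. For each $j\in\{0,\ldots,p-1\}$, the left profile prescribes how many vertices of $\Gamma$ are at distance $j$ from its first vertex. The right profile does the same for its last vertex. There are $n^{O(p)}$ labels. A \emph{placement} of a labeled group is a nondecreasing map from its vertices to $\{0,\ldots,pn\}$ that sends the first vertex to $0$, has the prescribed profiles, and sends the last vertex to a position $\Lambda$ with $\gamma^-+\Lambda+\gamma^+\geq p$.

We let $\Gamma'$ follow $\Gamma$ only if the gap $\gamma^+$ of $\Gamma$ equals the gap $\gamma^-$ of $\Gamma'$. Otherwise we set $\psi(\Gamma,\Gamma')=+\infty$. Given a labeled plan that obeys this rule and a placement of each group, we \emph{glue} them as follows. The groups of a chain are put one after another, separated by the prescribed gaps, and different chains are put far apart. By the condition on $\Lambda$, the resulting embedding follows the plan. In particular, every satisfied similar pair and every violated dissimilar pair lies inside a group or between consecutive groups.

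\emph{Local costs.}
For a set $P$ of pairs, let $\mu(P)$ be the optimum of the linear program
\[
\min_{y\geq0}\ \sum_v\deg(v)\,y_v+\sum_{\{v,w\}\in P}\max\{0,\,1-y_v-y_w\},
\]
where $v$ ranges over the endpoints of the pairs in $P$. The orders and labels of consecutive groups $\Gamma,\Gamma'$ determine the close pairs between them and the distances of these pairs. Let $P(\Gamma,\Gamma')$ be the set of violated dissimilar pairs between them. Let $\psi(\Gamma,\Gamma')$ be $\mu(P(\Gamma,\Gamma'))$ minus the number of satisfied similar pairs between them.

Given a placement of $\Gamma$ and an integer $i\geq0$, consider the pairs inside $\Gamma$ whose smaller position lies in $[ip,(i+1)p)$. Let $P_i$ be the set of violated dissimilar pairs among them, and let $m_i$ be the number of satisfied similar pairs among them. Let $\phi(\Gamma)$ be the minimum of $\sum_i(\mu(P_i)-m_i)$ over all placements, or $+\infty$ if there is none.

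We can compute $\phi(\Gamma)$, and a placement that attains it, in time $n^{O(p)}$. Try every admissible $\Lambda$. A placement is described by the nondecreasing sequence $(n_j)$, where $n_j$ is the number of vertices at positions at most $j$. The label and $\Lambda$ prescribe $n_j$ for $j<p$ and for $j\geq\Lambda-p$. The term $\mu(P_i)-m_i$ depends only on $n_{ip-1},\ldots,n_{(i+2)p-1}$. So a left-to-right dynamic program that remembers the last $2p+1$ values finds the minimum.

For a plan with placements, the sets $P_i$ and $P(\Gamma,\Gamma')$ partition the dissimilar pairs violated by the glued embedding. Each vertex is an endpoint in at most four of these sets: two inside its group and two between groups. Let $\Phi$ be the sum of $\mu(P)$ over all these sets, plus the number of violated similar pairs. The minimum of $\Phi$ over the placements is the value of the labeled plan plus $|\cS|$. By Lemma~\ref{lem:dp}, we can therefore minimize $\Phi$ over all labeled plans and placements in time $n^{O(p)}$.

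\emph{Comparison with the optimum.}
Suppose that $g$ follows some plan, and let $Z\subseteq X$. Replace $g$ by $\lfloor g\rfloor$. Since $p$ and $q$ are integers, distances that were at most $q$ remain at most $q$, and distances that were at least $p$ remain at least $p$. Then, in each chain, shrink to $p$ every gap between consecutive vertices that exceeds $p$, keeping different chains far apart. The new embedding still follows the plan and violates no new pair.

This embedding defines a label and a placement for each group, where we use the gap $p$ at the two ends of a chain. The condition $\gamma^-+\Lambda+\gamma^+\geq p$ holds because the predecessor and the successor of a group have no close pair between them. Taking $y$ to be the indicator of $Z$ in every linear program shows that $\Phi\leq4\,\cost(g,Z)$ for these placements. By Lemma~\ref{lem:plan}, the computed minimum is at most $4000\,\OPT$ with probability at least $1/2$.

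\emph{Rounding.}
Let $g'$ be the glued embedding that minimizes $\Phi$, and take an optimal solution of each of its linear programs. Let $Z'$ consist of the vertices that have $y_v\geq1/3$ in one of them. Each $v\in Z'$ contributes at least $\deg(v)/3$ to $\Phi$, and each violated dissimilar pair disjoint from $Z'$ contributes at least $1/3$. Hence $\cost(g',Z')\leq3\Phi$, which is at most $12000\,\OPT$ with probability at least $1/2$. As before, we move $Z'$ away and return the best of $O(\log n)$ runs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Suppose first that $\ell\leq2u$. Let $q=\lceil1/\eps\rceil$, $p=\lfloor q\ell/u\rfloor$ and $\ell'=pu/q$. Then $q\leq p\leq 2q$ and $\ell/(1+\eps)\leq\ell'\leq\ell$. If $p>q$, apply Theorem~\ref{thm:margin} with the thresholds $u$ and $\ell'$. If $p=q$, apply Theorem~\ref{thm:sharp} and realize its output with the threshold $u$. In both cases the optimum of the new problem is at most $\OPT$, and every pair satisfied in the new problem is satisfied with respect to $u$ and $\ell/(1+\eps)$.

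If $\ell>2u$, then every embedding violates a pair in each triangle that has two similar pairs and one dissimilar pair. Hence every fractional packing of such triangles has value at most $\OPT$. The pivot algorithm of \cite{ACN08} returns a clustering whose expected number of disagreements is at most three times the value of some such packing. Map each cluster to a single point, place these points $\ell$ apart, and return the best of $O(\log n)$ runs.
\end{proof}

\section{Hardness of learning the line with overlapping thresholds}\label{sec:hard}

When $\ell\leq u$, an interval of length $u$ can hold several mutually dissimilar objects. This allows us to encode graph coloring.

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Let $k=\lfloor u/\ell\rfloor+1\geq2$. Given a graph $K$ with $m\geq1$ edges, let $\tau$ be the minimum number of monochromatic edges in a $k$-coloring of $K$. Let $X$ be the vertex set of $M=32m$ disjoint copies of $K$. The edges of the copies are dissimilar, and all other pairs are similar. Placing color $i\in\{0,\ldots,k-1\}$ at the point $i\ell$ shows that $\OPT\leq M\tau$.

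Conversely, let $f$ be an embedding with $\cost(f)\leq Mm$. Repeatedly remove a leftmost and a rightmost point, as long as their distance exceeds $u$, and suppose that this happens $j$ times. Each of the $j^2$ pairs formed by a point removed on the left and a point removed on the right is at distance more than $u$, so it is dissimilar or violated. Hence $j^2\leq2Mm$, which gives $2j\leq M/2$. At least $M/2$ copies therefore lie entirely in one interval $[x,x+u]$, and one of them contains at most $2\,\cost(f)/M$ violated pairs. Color each vertex $v$ of this copy by $\lfloor(f(v)-x)/\ell\rfloor$. This uses at most $k$ colors, and every monochromatic edge is violated. It follows that
\[
M\tau/2\leq\OPT\leq M\tau .
\]
If $\ell\leq u/2$, then $k\geq3$, and deciding whether $\tau=0$ is the NP-complete $k$-colorability problem \cite{GJ79}. Otherwise $k=2$ and $\tau$ is the optimum of Min-UnCut. Under the Unique Games Conjecture, this is NP-hard to approximate within any constant factor \cite{Kho02,KKMO07}.
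\end{proof}

\end{document}
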